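\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fd}{\operatorname{fd}}

\title{Virtually fibered fillings and invariant slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a cusped hyperbolic three-manifold. We show that a proportion arbitrarily close to one of the Dehn fillings of $M$ have a cover which fibers over the circle and whose degree is at most a power of the logarithm of the filling coefficients. Apart from the exponent, this is best possible. It follows that for these fillings the virtual fibering theorem holds with a degree that is polynomial in the number of tetrahedra.
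\end{abstract}

\section{Introduction}

Throughout, $M$ is a compact, connected, oriented three-manifold whose interior is hyperbolic and whose boundary consists of tori $T_1,\dots,T_m$, with $m\ge1$. A \emph{bundle} is a manifold that fibers over the circle. The \emph{fibering degree} $\fd(X)$ of a manifold $X$ is the least degree of a cover of $X$ that is a bundle. A \emph{multislope} $\alpha=(\alpha_1,\dots,\alpha_m)$ is a choice of a primitive homology class on each $T_i$, and $M(\alpha)$ is the corresponding Dehn filling. Using fixed bases we regard $\alpha$ as a point of $\Z^{2m}$, and we let $|\alpha|$ be the maximum of $3$ and the absolute values of its coordinates. The \emph{density} of a set of multislopes is the lower limit, as $T\to\infty$, of its proportion among those with $|\alpha|\le T$.

Cooper and Long \cite{CL} and Cooper and Walsh \cite{CW1,CW2} found Haken covers of infinitely many fillings by filling a single cover of $M$. Agol \cite{Ag1,Ag2} and Wise \cite{Wise} later proved that every hyperbolic three-manifold of finite volume is covered by a bundle. Their theorems come with no estimate for the degree, and Agol \cite{Ag3} asked for one, already for Haken covers, in terms of the number of tetrahedra. By the theorem of J{\o}rgensen and Thurston, the closed hyperbolic three-manifolds of volume less than a given constant are fillings of finitely many manifolds $M$. We determine the fibering degree of a typical filling up to a power.

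\begin{theorem}\label{main}
\begin{enumerate}
\item For every $\varepsilon>0$ there is $C$ such that
$$\fd(M(\alpha))\le(\log|\alpha|)^C$$
for a set of multislopes of density at least $1-\varepsilon$.
\item There is $c>0$ such that $\fd(M(\alpha))\ge c\log|\alpha|/\log\log|\alpha|$ for a set of multislopes of density one.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{tet}
For every $\varepsilon>0$ there are a constant $C$ and a set of multislopes $\alpha$ of density at least $1-\varepsilon$ with the following property. If $M(\alpha)$ has a triangulation with $t$ tetrahedra, then it is covered by a bundle with degree at most $t^C$.
\end{corollary}

The set in part (1) is obtained by discarding finitely many slopes on each torus and a small proportion of the residue classes modulo two primes. The fillings that remain have Haken covers of bounded degree, so part (2) separates the virtual fibering theorem quantitatively from the virtual Haken theorem. We do not obtain a bound for the discarded classes, and our exponent $C$ depends on both $M$ and $\varepsilon$.

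Following \cite{CW1}, a surface in a cover of $M$ has \emph{invariant slope} $\alpha$ if its boundary is non-empty and each boundary curve over $T_i$ projects to a non-zero multiple of $\alpha_i$. The proof also gives the following, in which there are no congruence conditions.

\begin{theorem}\label{slope}
There are a constant $C$ and finitely many slopes on each $T_i$ such that, for every multislope $\alpha$ avoiding them, $M$ is covered with degree at most $(\log|\alpha|)^C$ by a bundle whose fiber has invariant slope $\alpha$.
\end{theorem}

There are two main ideas. The first is to write the binary digits of $\alpha$ into a permutation representation of a free group, and so obtain a small cover containing a surface of invariant slope $\alpha$ that meets every boundary torus. This is done in Section~\ref{surfaces}. It borrows from Sun's work on virtual domination \cite{Sun2,Sun3} the device of replacing the $2$--cells of a model manifold by surfaces made of good pants. The second idea is that such a surface can be turned into a fiber by adding closed surfaces from two covers of bounded degree. For this we need a relative form of Agol's fibering criterion \cite{Ag1}. We prove it in the next section by adapting Kielak's algebraic proof of that criterion \cite{Kielak}.

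\section{Bundles and height functions}\label{heights}

Let $\Gamma=\pi_1M$. This group satisfies the Atiyah conjecture \cite{FL}, so $\Q\Gamma$ lies in Linnell's division ring $\D$. For $L\le\Gamma$ let $\D(L)$ be the division subring generated by $\Q L$. We use the following standard facts; see \cite[Chapter 10]{Luck} and \cite{Kielak}. Every element of $\D(L)$ is an entry of the inverse of a square matrix over $\Q L$. If $L'$ is normal in $L$, then coset representatives of $L'$ in $L$ are linearly independent over $\D(L')$. Their span $\D(L')L$ equals $\D(L)$ when $L/L'$ is finite. It is an Ore domain with division ring of fractions $\D(L)$ when $L/L'$ is torsion-free abelian.

A homomorphism $\psi\colon L\to\R$ grades the ring $\D(\ker\psi)L$. The \emph{completion} of a graded subring consists of the series with only finitely many terms of degree below any given bound. The completion of $\D(\ker\psi)L$ is a division ring, and so it contains $\D(L)$. The completion of $\Q L$ is the Novikov ring.

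\medskip\noindent{\bf Definitions}\quad
Let $H$ have finite index in $\Gamma$ and let $\phi\colon H\to\R$ be a homomorphism. A \emph{height function} for $\phi$ is a map $f\colon\Gamma\to\R$ with $f(hx)=\phi(h)+f(x)$ for all $h\in H$ and $x\in\Gamma$. A sum of height functions is a height function, for the intersection of the subgroups.

Let $\Lambda_f$ be the space of formal rational combinations of elements of $\Gamma$ with finitely many terms below each level of $f$. Let $\Op_f$ be the ring of rational $\Gamma\times\Gamma$ matrices $U$ whose rows lie in $\Lambda_f$ and for which $f(y)-f(x)$ is bounded below on $\{U_{xy}\ne0\}$. Right multiplication embeds $\Q\Gamma$ in $\Op_f$. A square matrix over $\Q\Gamma$ is \emph{regular} if it is invertible over $\D$, and \emph{$f$--invertible} if it is invertible over $\Op_f$.

\medskip
A matrix over $\Q L$ acts separately on each coset $xL$, and so does its inverse over $\Op_f$. Thus $f$--invertibility of such a matrix is unaffected by adding to $f$ a height function that is constant on each coset $xL$.

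\begin{lemma}\label{fox}
There is a regular matrix $A_M$ over $\Q\Gamma$ with the following property. If $f$ is a height function for a non-zero $\phi\colon H\to\R$ and $A_M$ is $f$--invertible, then $\phi$ lies in the open cone over a fibered face of the cover corresponding to $H$.
\end{lemma}

\begin{proof}
The manifold $M$ is homotopy equivalent to a presentation complex with one more generator than relators, and it is acyclic over $\D$ by \cite{LL}. Choose a generator $g\ne1$ and delete its column from the Fox matrix. The resulting square matrix $A_M$ is regular.

Suppose it is $f$--invertible. Then every $1$--cycle with coefficients in $\Lambda_f$ is homologous to one supported on the edge $g$, whose coefficient $v$ satisfies $vg=v$. For each $x$ the numbers $f(xg^n)$ are bounded above as $n\to+\infty$ or as $n\to-\infty$. Hence $v=0$, and $H_1(\Gamma;\Lambda_f)=0$. This is the first homology of $H$ with coefficients in the Novikov ring of $\phi$. By Sikorav's theorem (see \cite{Kielak}), $\phi$ lies in the Bieri--Neumann--Strebel invariant of $H$. By \cite[Theorem E]{BNS} that invariant is the union of the fibered cones.
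\end{proof}

\begin{lemma}\label{identities}
Suppose $A$ is $f$--invertible. Then $A$ is regular, and the subring of $\D$ generated by $\Q\Gamma$ and the entries of $A^{-1}$ is naturally isomorphic to the corresponding subring of $\Op_f$.
\end{lemma}

\begin{proof}
We may regard $f$ as a height function for $\phi\colon H\to\R$ with $H$ normal of index $d$. The $H$--invariant elements of $\Op_f$ include the entries of $A$ and its inverse. They form the ring of $d\times d$ matrices over the Novikov ring of $\phi$. Likewise $\D$ acts on itself by $d\times d$ matrices over $\D(H)$. The Novikov ring and $\D(H)$ both lie in the completion of $\D(\ker\phi)H$. So both subrings lie in one matrix ring, where they coincide.
\end{proof}

\noindent{\bf Definition}\quad
Let $A$ be a square matrix over $\Q L$, let $\psi\colon L\to\R$ be a homomorphism, and let $A'$ be a regular matrix over $\Q[\ker\psi]$. We say that $A$ \emph{reduces along $\psi$} to $A'$ if $A$ is invertible over the completion of the ring generated by $\Q L$ and the entries of $A'^{-1}$.

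\begin{lemma}\label{step}
Let $A$ be a square matrix over $\Q L$. Let $f_0$ be a height function for $\phi\colon H\to\R$, where $H$ contains every conjugate of $L$. For $x\in\Gamma$ define $\psi_x\colon L\to\R$ by $\psi_x(l)=\phi(xlx^{-1})$. Suppose that $A$ reduces along each $\psi_x$ to an $f$--invertible matrix. Then $A$ is $(nf_0+f)$--invertible for all large $n$.
\end{lemma}

\begin{proof}
Fix $x$. Truncating the inverse of $A$ in the completion gives a matrix $B$ with $AB=I-Z$ and $BA=I-Z'$, where the entries of $Z$ and $Z'$ are finite sums of terms of positive degree. By Lemma~\ref{identities} these equations hold over $\Op_f$.

We have $f_0(xl)=f_0(x)+\psi_x(l)$. So on the coset $xL$ a term of degree $k$ raises $f_0$ by exactly $k$, while it lowers $f$ by a bounded amount. On this coset, therefore, $B$ lowers $nf_0+f$ by a bounded amount, and for large $n$ both $Z$ and $Z'$ raise it by at least $1$. The geometric series in $Z$ and $Z'$ converge, so $A$ is invertible on $xL$. There are only finitely many different $\psi_x$, so the bounds are uniform in $x$.
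\end{proof}

\noindent{\bf Definition}\quad
A \emph{tower} consists of finite-index normal subgroups $H_0\ge H_1\ge\cdots$ of $\Gamma$, homomorphisms $\phi_i\colon H_i\to\R$, and height functions $f_i$ for them. We require that $\ker\phi_i$ is normal in $\Gamma$ and that $\ker\phi_{i+1}\le\ker\phi_i\le H_{i+1}$. The \emph{kernel} of the tower is $\bigcap_i\ker\phi_i$.

\medskip
When the kernel is trivial the next result is essentially Kielak's theorem \cite{Kielak}.

\begin{theorem}\label{descent}
Suppose we are given a tower with kernel $R$, a subgroup $L\le\Gamma$, and a regular matrix $A$ over $\Q L$. Then there is a regular matrix $A'$ over $\Q[L\cap R]$ such that the following holds for all large $d$. For every height function $f$ for which $A'$ is $f$--invertible, $A$ is
$$(n_0f_0+\dots+n_df_d+f)\text{--invertible}$$
provided that $n_d,n_{d-1},\dots,n_0$ are chosen, in that order, sufficiently large.
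\end{theorem}

\begin{proof}
Put $L_0=L\cap H_0$ and $L_{i+1}=L\cap\ker\phi_i$, and let $E=\D(L\cap R)$. Using coset representatives we rewrite $A$ as a larger matrix over $\Q L_0$. This changes heights by a bounded amount, so it affects neither regularity nor $f$--invertibility. Thus we may assume $L=L_0$. Let $\Psi_i$ be the finite set of homomorphisms $l\mapsto\phi_i(xlx^{-1})$ on $L_i$, for $x\in\Gamma$. Each has kernel $L_{i+1}$.

We define sets $\T(i,d)$ of square matrices over $\Q L_i$. The set $\T(i,0)$ consists of those that are invertible over $EL_i$. The set $\T(i,d+1)$ consists of those that reduce along each $\psi\in\Psi_i$ to a member of $\T(i+1,d)$. By induction these sets increase with $d$, and they are closed under direct sums and under conjugation by $L$. Let $S(i,d)\subset\D(L_i)$ be the ring generated by $\Q L_i$ and the entries of inverses of members of $\T(i,d)$, and let $S(i)=\bigcup_dS(i,d)$. Then $S(i,0)=EL_i$, and we have the following.
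\begin{enumerate}
\item[(a)] For each $\psi\in\Psi_i$, the ring $S(i,d+1)$ lies in the completion of $S(i+1,d)L_i$.
\item[(b)] If a matrix over $\Q L_i$ is invertible over the completion of $S(i+1)L_i$ for each $\psi\in\Psi_i$, then it lies in some $\T(i,d)$.
\end{enumerate}
Statement (a) is immediate from the definition. For (b), the inverse is recovered from a truncation by a geometric series, and the truncation involves only finitely many elements of $S(i+1)$.

We claim that each $S(i)$ is a division ring. Let $0\ne y\in S(i)$. Consider the elements $uB^{-1}v$, where the row $u$, the matrix $B$ and the column $v$ have entries in $\Q L_i$ and $B$ is invertible over $S(i)$. Block triangular matrices show that these form a ring, so $y$ has this form. Suppose that, for each $\psi\in\Psi_i$, the leading coefficient of $y$ is a unit of $S(i+1)$. Then $y$ is invertible in each completion of $S(i+1)L_i$, and therefore so is
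$$\begin{pmatrix}B&v\\u&0\end{pmatrix}.$$
The inverse of this matrix has corner entry $-y^{-1}$. By (b), $y$ is then a unit of $S(i)$.

Now suppose $y\in S(i,d)$ and use induction on $d$, for all $i$ at once. If $d>0$, the leading coefficients of $y$ lie in $S(i+1,d-1)$ by (a), so they are units. If $d=0$, then $y$ is a finite $E$--linear combination of elements of $L_i$ that are distinct modulo $L_j$ for some $j\ge i$. When $j=i$ there is only one term, so $y$ is a unit. When $j>i$ the leading coefficients have the same form with $i+1$ in place of $i$, and we use induction on $j-i$. This proves the claim.

It follows that $S(0)=\D(L)$. So $A$ is invertible over $S(0)$, and by (a) and (b) it lies in some $\T(0,d+1)$. Following the reductions leads to finitely many members of $\T(d+1,0)$. Their inverses involve finitely many elements of $E$. Choose a regular matrix $A'$ over $\Q[L\cap R]$ whose inverse has all these among its entries.

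If $A'$ is $f$--invertible, then so are these members of $\T(d+1,0)$, by Lemma~\ref{identities}. Applying Lemma~\ref{step} with $f_d,\dots,f_0$ in turn gives the conclusion. Finally we may increase $d$, because every $f_i$ is constant on the cosets of $R$.
\end{proof}

\section{Surfaces of invariant slope}\label{surfaces}

Let $P_i=\pi_1T_i$. For a tuple $K=(K_1,\dots,K_m)$ of finite-index subgroups $K_i\le P_i$, let $R_K$ be their normal closure in $\Gamma$. We say that a statement holds for \emph{long} $K$ if it holds whenever the $K_i$ avoid a certain finite set of non-trivial elements. We quote the following.

\begin{theorem}\label{filling}
\begin{enumerate}
\item For long $K$, the group $\Gamma/R_K$ is word-hyperbolic and virtually compact special.
\item Let $\Pi\le\Gamma$ be geometrically finite, and suppose that $\Pi$ contains every conjugate of a $P_i$ that it meets non-trivially. Let $g\in\Gamma-\Pi$. For long $K$, the image of $\Pi$ in $\Gamma/R_K$ is quasiconvex and does not contain the image of $g$. Moreover $\Pi\cap R_K$ is generated by the conjugates of the $K_i$ that lie in $\Pi$.
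\end{enumerate}
\end{theorem}

Part (1) is due to Einstein and Groves \cite{EG1,EG2}, using the closed quasi-Fuchsian surfaces of Cooper and Futer \cite{CF}. (These surfaces carry no parabolics. So the cell stabilizers of the dual cube complex are trivial or are whole cusp groups, and no further condition on $K$ arises.) Part (2) is due to Agol, Groves and Manning \cite[Propositions 4.3--4.5]{AGM}. We also use the consequence of tameness \cite{AgT,CG} and the covering theorem \cite{Canary} that a finitely generated subgroup of $\Gamma$ is geometrically finite unless it is a virtual fiber group.

A cohomology class on a finite cover of $M$ has \emph{invariant slope} $\alpha$ if, for each $i$ and on every boundary torus over $T_i$, it is non-zero and kills a multiple of $\alpha_i$. The aim of this section is the following.

\begin{theorem}\label{classes}
There is a slope $\mu_i$ on each $T_i$ with the following property. For long $K$ there is a constant $C$ such that, for every multislope $\alpha$ avoiding the $\mu_i$, there are a subgroup $H_\alpha\ge R_K$ of index at most $(\log|\alpha|)^C$ in $\Gamma$ and a class $\phi_\alpha\colon H_\alpha\to\Z$ of invariant slope $\alpha$.
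\end{theorem}

We first do the arithmetic in a model manifold. If $X$ is a space with a homomorphism from $\pi_1X$ to a group $F$, and $\Omega$ is a finite $F$--set, then $X_\Omega$ denotes the associated cover. It may be disconnected.

\begin{lemma}\label{model}
There are a compact, connected, oriented three-manifold $Y$ with $\partial Y=\partial M$, a homomorphism $H_1(Y)\to H_1(M)$ commuting with the inclusions of the boundary, and a homomorphism $\theta$ from $\pi_1Y$ to a free group $F$ that kills the boundary tori, with the following property. For each $i$ and each slope $\alpha_i$ on $T_i$, other than one slope $\mu_i$, there is an $F$--set $\Omega$ of size $O(\log|\alpha_i|)$ such that a linear combination of all the lifts of $\alpha_i$, with every coefficient non-zero, vanishes in $H_1(Y_\Omega;\Q)$.
\end{lemma}

\begin{proof}
Describe $M$ by a framed link in $S^3$ with $t$ components, of which the first $m$ are drilled out and the rest are surgered. Let $\mu_i,\lambda_i$ be the meridian and zero-framing of the $i$th drilled component. Add $t+2$ split, zero-framed unknots, to be surgered, and let $B_0$ be the linking matrix.

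Let $r$ be an absolute constant, specified below. Let $F$ be free on letters $g_{jkl},h_{jkl}$, where $j,k$ index the components and $1\le l\le r$. Define a matrix over $\Z F$ by
$$\Xi_{jk}=\sum_{l=1}^r(g_{jkl}-h_{jkl}).$$
Place the link in a ball in a connected sum of copies of $S^1\times S^2$ with fundamental group $F$. For each term $\pm g$ of $\Xi_{jk}$, push a finger of the $j$th component around $g$ and clasp it with the $k$th component, with that sign. The components remain null-homotopic. Their equivariant linking matrix is $B=B_0+\Xi+\Xi^*$, where $*$ denotes transposition combined with inversion in $F$. Drilling and surgery now give $Y$. Since $\Xi$ has augmentation zero, $H_1(Y)$ is the direct sum of $H_1(M)$ and a free abelian group, compatibly with the boundary.

Lift the link to the cover given by an $F$--set $\Omega$. Its components are null-homologous. So any vector $w$ of rational values on the meridians is attained by a cohomology class of the link complement, and the values of this class on the framing curves are $Bw$. Write $\alpha_i=a\mu_i+b\lambda_i$ with $b\ne0$, and put $s=-a/b$. We seek $w$ whose $i$th block $x$ has no zero entry, whose blocks for the other drilled components vanish, and which satisfies
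\begin{equation}\label{eigen}
Bw=sx,
\end{equation}
where $x$ is extended by zero to the other blocks. The class then extends over $Y_\Omega$. On each torus over $T_i$ it is non-zero and kills $\alpha_i$, and it vanishes on the other tori. The boundary of its Poincar\'e dual is the required relation.

Take $\Omega=\{1,\dots,n\}\times\{\pm1\}$, with $F$ acting by signed permutations, and consider only vectors that are odd in the second coordinate. Each block then has $n$ variables. Let $U$ be any integer matrix on these variables in which the absolute values in each row and column sum to at most $r$. By K\"onig's edge-coloring theorem, each $n\times n$ block of $U$ is a sum of $r$ partial signed permutation matrices. Twice such a matrix is a difference of two signed permutation matrices. So we can choose the action of $F$ to make $\Xi$ act as $2U$. Then
$$Bw=B_0w+2\nabla\Phi(w),\qquad\text{where }\Phi(w)=w^{t}Uw.$$

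We construct $\Phi$ from a list of linear equations $c_k=0$ in the first $t+1$ blocks. These say that $x_1=x_2,\dots,x_{n-1}=x_n$, that the other variables in the first $t$ blocks vanish, and that
$$x_1=4by,\qquad z=-any$$
for two variables $y,z$ in block $t+1$. The last two conditions are imposed by binary expansion, using auxiliary variables in block $t+1$ and equations of the forms $y_{k+1}=y_k$ and $v_{k+1}=2v_k+\epsilon_ky_k$ with $\epsilon_k\in\{0,\pm1\}$. The starting values $v_0$ and all unused variables of this block are set to zero. This needs $O(\log|\alpha_i|+\log n)$ auxiliary variables, so we may take $n=O(\log|\alpha_i|)$. There are at most $(t+1)n$ equations, and their solutions form a line. Let $w_0$ be the solution with $y=1$.

Assign to each equation a different variable $m_k$ from the last $t+1$ blocks, and put
$$\Phi=x_1z+\sum_km_kc_k.$$
The coefficients are bounded, and each variable occurs a bounded number of times. This determines $r$. The inner product of $w_0$ with the vector $B_0w_0+2\nabla(x_1z)-sx$, evaluated at $w_0$, is
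$$4x_1z-snx_1^2=-16abn+16abn=0.$$
So this vector is a linear combination of the gradients of the $c_k$, and we may choose the $m_k$ to cancel it. The derivative of $\Phi$ with respect to $m_k$ is $c_k(w_0)=0$, and the added unknots have zero rows and columns in $B_0$. This gives \eqref{eigen}.
\end{proof}

Next we need surfaces in $M$ to take the place of the $2$--cells of $Y$.

\medskip\noindent{\bf Definitions}\quad
Fix $0<\eta<\pi/10$. Suppose a loxodromic element is $\zeta\mapsto e^{\ell}\zeta$ in a M\"obius coordinate on the sphere at infinity, with $|\operatorname{Im}\ell|<\pi$. A \emph{sector} for it is an open set of the form
$$\{\,c\,e^{t\ell+iu}: t\in\R,\ |u|<\eta\,\},\qquad c\ne0.$$
Consider a compact, connected, oriented surface of negative Euler characteristic, mapped $\pi_1$--injectively to $M$ with no parabolics. Suppose that a sector is chosen for each boundary component, and hence for each boundary line of the universal cover. The surface is \emph{wide} if, for any two of these lines, the complements of their sectors are separated by a round circle.

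A closed geodesic is \emph{$(R,\epsilon)$--good} if its complex length is within $2\epsilon$ of $2R$. Its \emph{depth} is the greatest distance it penetrates into a fixed system of cusps. We refer to \cite{KW} for good pants, their feet, and good assemblies.

\medskip
The next lemma is a variant of constructions of Liu and Markovi\'c \cite{LM} and Sun \cite{Sun2}.

\begin{lemma}\label{pages}
Let $\epsilon$ be sufficiently small in terms of $\eta$, and let $R$ be a sufficiently large integer. Let $w$ be a null-homologous $(R,\epsilon)$--good curve of depth less than $4\log R$, with a chosen sector. Then two copies of $w$ bound an oriented surface that is a union of wide surfaces. The two sectors along each interior gluing curve are disjoint, and the sector at each copy of $w$ is the chosen one.
\end{lemma}

\begin{proof}
We use three known results.
\begin{enumerate}
\item[(a)] Two copies of $w$ bound an oriented union of good pants of depth less than $7\log R$, with no condition on the gluing. This follows from Sun's identification of the panted cobordism group with the first homology of the frame bundle \cite[Theorem 1.1]{Sun1}.
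\item[(b)] Every good pants of depth less than $7\log R$ occurs in a closed good assembly. Every good curve of such depth is a cuff of a pants in a closed good assembly, with foot within $\epsilon$ of any given normal vector. Indeed, the construction of Kahn and Wright \cite[Section 5]{KW} uses all good pants up to a depth that is a large multiple of $\log R$, and their feet are equidistributed along such curves.
\item[(c)] A closed good assembly is quasi-Fuchsian, and it is close to a Fuchsian model in the following sense. Frame its cuffs by the slowly and constantly turning normal fields through the feet. There is an equivariant map from the framed cuffs of the model to those of the assembly which, on sets of any given diameter $\rho$, is within $C(\rho)\epsilon$ of an isometry \cite[Section 2 and Appendix]{KW}.
\end{enumerate}

Take two cuffs in the universal cover that are far apart in the model. By (c), their common perpendicular corresponds to a broken geodesic with long segments and small bends, which leaves both cuffs nearly in the directions of the framings. So, for small $\epsilon$, the actual common perpendicular is long and its ends make angles less than $\eta/4$ with the framings. The framing on either side of a cuff points along the central spiral of a sector. It follows that the plane bisecting the perpendicular separates the complements of the two sectors. This remains true if the sectors are rotated by angles less than $\eta/4$.

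Let $X$ be a pants or a cuff in a closed good assembly. By Scott's theorem \cite{Scott}, the model has a finite cover to which $X$ lifts homeomorphically with as large an embedded collar as we wish. The components of the complement of this lift are then wide. Together with (b), this has two consequences. First, each pants in (a) can be replaced by a union of wide surfaces with the same oriented boundary. Second, for each of the curves $\gamma$ in (a) there is a union of wide surfaces with boundary $\gamma-\gamma$, whose sectors are any prescribed opposite pair. We call this a connector.

Replace every pants in (a). Attach a connector at each copy of $w$, so that the free end has the chosen sector. Finally, at each gluing curve insert one further connector whose sectors are disjoint from the two already there.
\end{proof}

\begin{lemma}\label{complex}
There are a finite connected complex $Z$ containing one or two copies of $\partial M$, a $\pi_1$--injective map $Z\to M$ that is the inclusion on each copy, and a homomorphism $\theta\colon\pi_1Z\to F$ that kills the tori, with the following properties.
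\begin{enumerate}
\item The subgroup $\Pi=\pi_1Z$ is geometrically finite. Each of its parabolic elements is conjugate in $\Pi$ into one of the torus groups, and distinct torus groups are not conjugate in $\Pi$.
\item If $\alpha_i$ and $\Omega$ are as in Lemma~\ref{model}, then a linear combination of all the lifts of the copies of $\alpha_i$, with every coefficient non-zero, vanishes in $H_1(Z_\Omega;\Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $T_i$ as the quotient by $P_i$ of the sphere at infinity minus the parabolic fixed point. In this Euclidean plane choose a lattice triangle of least area with no obtuse angle, and join its vertices to its Fermat point. The translates of this tripod form a honeycomb with all angles $2\pi/3$. Its image is dual to a one-vertex triangulation of $T_i$. Extend these triangulations over $Y$, allowing simplices that are not embedded. Then subdivide one tetrahedron by coning from an interior point.

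Let $Z_0$ be the union of $\partial Y$ and the dual $1$--skeleton. Each edge $e$ has a dual $2$--cell, attached along a loop $w_e$ in $Z_0$. The union $Y'$ of $Z_0$ and these cells has the same fundamental group as $Y$. We first map $Z_0$ to $M$ so that Lemma~\ref{pages} applies to every $w_e$.

The frontier of a regular neighborhood of $Z_0$ is made from the tori $T_i$ and one sphere for each tetrahedron, joined by one tube for each triangle. The $w_e$ are disjoint curves on this surface. They follow the honeycombs on the tori and a tetrahedral graph on each sphere. The tubes are attached at the vertices of these graphs, which we call \emph{ports}. Orient the frontier to agree with the complex structures on the tori. Identify each sphere with the sphere at infinity, preserving orientation, so that its graph is a regular spherical tetrahedron. All the graphs now consist of circular arcs meeting at angles $2\pi/3$. Choose $\eta$ so that in each graph the closed lenses of half-angle $3\eta$ about the arcs meet only at their endpoints.

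Choose a M\"obius coordinate vanishing at each port, equivariantly on the honeycombs. We require that, if $z,z'$ are the coordinates at the ends of a tube, then the relation $zz'=1$ matches the directions of the three arcs as the curves $w_e$ do. Each arc is the positive real axis in some M\"obius coordinate $\zeta$. At its two ends, $\zeta$ and $1/\zeta$ are asymptotic to multiples $c$ and $c'$ of the port coordinates. Call $-\log|cc'|$ the \emph{weight} of the arc.

We claim that the coordinates can be rescaled so that every $w_e$ has total weight zero. Rescaling at one end of a tube adds an arbitrary constant to the weights for the three edges of the corresponding triangle. So it suffices to show that a function on edges which sums to zero around every triangle must vanish. Such a function agrees on opposite edges of each tetrahedron. Hence it is constant, and so zero, on the ten edges of the subdivided tetrahedron. Vanishing then spreads across faces to all of $Y$. This proves the claim.

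Choose a loxodromic $a\in[\Gamma,\Gamma]$ and a coordinate $\xi$ in which it is multiplication by $\kappa$, where $|\kappa|>1$. The group $[\Gamma,\Gamma]$ has full limit set. By the density of horospheres in the frame bundle \cite{Ferte}, the orbit under this group of a non-zero tangent vector at a fixed point of $a$ is dense in the tangent bundle of the sphere.

Let $\delta>0$. For each tube we can therefore choose $g_1,g_2\in\Gamma$, in any given cosets of $[\Gamma,\Gamma]$, so that the coordinates $\xi\circ g_2$ and $1/(\xi\circ g_1^{-1})$ have zeros and derivatives there within $\delta$ of those of $z$ and $z'$. Adopt these as the port coordinates, moving the ports and arcs slightly. Then
$$\gamma=g_1a^ng_2$$
is the map $zz'=\kappa^{-n}$. It carries the exterior of the disc $|z|\le r$ onto the disc $|z'|<r$, where $r=|\kappa|^{-n/2}$.

Labelling the edges of $Z_0$ by these elements defines a map $Z_0\to M$ that extends the inclusion of $\partial M$. We choose the cosets so that the induced map on $H_1$ is the composite $H_1(Z_0)\to H_1(Y)\to H_1(M)$. Then every $w_e$ is null-homologous in $M$. Let $n\to\infty$ along a sequence for which $n\log\kappa\to0$ modulo $2\Z+2\pi i\Z$.

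For large $n$ the discs of radius $r$ about the ports of each graph are disjoint. Klein's combination theorem shows that $\pi_1Z_0$ injects in $\Gamma$, and that its only parabolics are conjugate into the torus groups. It also shows that the spheres and planes, with these discs removed, develop onto regions with disjoint interiors.

A lift of $w_e$ follows a bi-infinite sequence of arcs. Let $A_j$ be the annulus between the discs at the two ends of the $j$th arc. These annuli tile the complement of the two fixed points of the corresponding conjugate of $w_e$. In the port coordinates of the $j$th arc, those fixed points lie within $O(r^2)$ of its ends. So a coordinate $\zeta_e$ sending them to $0$ and $\infty$ agrees on $A_j$ with a multiple of the coordinate of that arc, up to a factor $1+O(r)$. For large $n$, the argument of $\zeta_e$ therefore changes by $O(\delta)$ from one arc to the next.

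It follows that the complex length of $w_e$ is within $O(\delta)$ of an even integer, which tends to infinity with $n$. It also follows that, for small $\delta$, there is a sector for $w_e$ that meets each $A_j$ inside the lens of half-angle $2\eta$ about the $j$th arc. The sectors of all the lifts of all the $w_e$ are thus pairwise disjoint. Finally, the geodesic $w_e$ consists, up to bounded error, of a bounded number of long segments of the axis of $a$. So its depth stays bounded.

Choose $\delta$ small compared with the $\epsilon$ of Lemma~\ref{pages}, and then $n$ large. The lemma gives a surface for each $w_e$ and its sector. Attach the two boundary curves of this surface to two different copies of $Z_0$, and let $Z$ be the component containing the first copy. Mapping each surface to the corresponding $2$--cell gives a map $Z\to Y'$, and hence $\theta$. The relation in Lemma~\ref{model} is realized by a chain in $Y'_\Omega$. Replacing each lifted $2$--cell by the lifted surface proves (2).

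Regard $Z$ as a graph of spaces whose vertex spaces are the copies of $Z_0$ and the wide surfaces, and consider its Bass--Serre tree. For a vertex $v$ and an edge $b$ at $v$, let $X(v,b)$ be the sector of $b$ if $v$ comes from $Z_0$, and the complement of the sector of $b$ if $v$ comes from a wide surface. For fixed $v$ these sets are disjoint. If $b$ joins $v$ to $v'$, then $X(v,b)\cup X(v',b)$ is the whole sphere. Hence the sets $X(v,b)$ are nested along any path without backtracking.

Suppose $g\in\pi_1Z$ translates along an axis in the tree. The axis passes through a wide vertex $v$, entering along $b^-$ and leaving along $b^+$. Choose a closed round disc $\Delta$ that misses $X(v,b^-)$ and contains $X(v,b^+)$ in its interior. By nesting, $g\Delta\subset X(v,b^+)$, so $g$ maps to a loxodromic element. Every other element lies in a vertex group. Thus $\pi_1Z$ injects and has only the stated parabolics. The edge groups are cyclic, so distinct torus groups are not conjugate. Since $\Pi$ contains $\Z^2$, it is not a virtual fiber group, and so it is geometrically finite.
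\end{proof}

\begin{proof}[Proof of Theorem~\ref{classes}]
Take $K$ long enough for Theorem~\ref{filling} to apply to $\Pi$. Then $\theta$ descends to the image $\bar\Pi$ of $\Pi$ in $G=\Gamma/R_K$. If $Z$ contains two copies of $T_i$, their groups are conjugate by an element $g_i\in\Gamma-\Pi$, and we may assume that the image of $g_i$ is not in $\bar\Pi$.

Quasiconvex subgroups of a hyperbolic, compact special group are separable and are virtual retracts \cite{HW}. So there are a finite-index normal subgroup $Q\le G$ and a homomorphism $Q\to F$ that agrees with $\theta$ on $\bar\Pi\cap Q$, such that no $g_i$ maps into $\bar\Pi Q$. Let $N\to M$ and $Z'\to Z$ be the covers corresponding to $Q$ and $\bar\Pi\cap Q$.

The map $Z'\to N$ takes distinct tori homeomorphically to distinct boundary tori. For tori over the same torus of $Z$ this holds because $\Pi$ contains the whole cusp group. For tori over different copies of $T_i$ it holds by the condition on $g_i$. The same is then true of $Z'_\Omega\to N_\Omega$ for every $\Omega$.

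Fix $i$ and a torus of $N$ over $T_i$ in the image of $Z'$. Take $\Omega$ from Lemma~\ref{model}. Transfer the relation of Lemma~\ref{complex}(2) to $Z'_\Omega$ and map it into $N_\Omega$. By duality we get a cohomology class on $N_\Omega$ that kills a multiple of $\alpha_j$ on each torus over $T_j$, for every $j$, and is non-zero on every torus over the fixed one.

The cover $N\to M$ is regular, so there is such a cover of $N$, with such a class, for each of the $k$ boundary tori of $N$. Take a component of the fiber product of these $k$ covers. A generic integer combination of the pulled-back classes has invariant slope $\alpha$. The degree is $O((\log|\alpha|)^k)$, and $k$ does not depend on $\alpha$. All the covers used come from subgroups of $G$, so the resulting subgroup contains $R_K$.
\end{proof}

\section{Virtually fibered fillings}

The upper bounds all come from the following lemma.

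\begin{lemma}\label{mainlemma}
For long $K$ there is a finite set of slopes on each $T_i$ with the following property. For long $K'$, in a sense depending on $K$, there is a constant $C$ such that every multislope $\alpha$ avoiding these slopes is the invariant slope of a fiber in a cover of degree at most $(\log|\alpha|)^C$. The fundamental group of this cover contains $R_K\cap R_{K'}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{filling} and \cite{Ag1}, the group $\Gamma/R_K$ is virtually residually finite rationally solvable. This means that it has finite-index subgroups $Q_0\ge Q_1\ge\cdots$ with trivial intersection, such that $Q_{i+1}$ contains the kernel of $Q_i\to H_1(Q_i;\Q)$. Passing to normal cores preserves this property, so we take the $Q_i$ normal. Let $H_i$ be the preimage of $Q_i$ in $\Gamma$, and define $\phi_i$ by embedding the free abelianization of $Q_i$ in $\R$. This is a tower with kernel $R_K$, and every $\phi_i$ vanishes on the boundary tori.

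Apply Theorem~\ref{descent} to this tower and the matrix $A_M$ of Lemma~\ref{fox}. We obtain an integer $d$ and a regular matrix $A$ over $\Q L$, where $L$ is a finitely generated subgroup of $R_K$.

We claim that there is a finite list of regular matrices such that $A$ reduces along every homomorphism $\psi\colon L\to\R$ to one of them. Let $L'$ be the kernel of $L\to H_1(L;\Q)$. By the Ore property, $A^{-1}=Bp^{-1}$ with $B$ and $p$ defined over $\D(L')L$. Write $p=\sum_jp_jl_j$, where $0\ne p_j\in\D(L')$ and the $l_j$ are distinct modulo $L'$. For each non-empty set $J$ of indices choose $j_0\in J$, and put
$$u_J=\sum_{j\in J}p_jl_jl_{j_0}^{-1},\qquad L_J=\langle\,L',\ l_jl_{j_0}^{-1}\ (j\in J)\,\rangle.$$
Choose a regular matrix $A_J$ over $\Q L_J$ whose inverse has among its entries $u_J^{-1}$ and all the coefficients in $\D(L')$ of $B$ and $p$. If $J$ is the set of indices minimizing $\psi(l_j)$, then $L_J\le\ker\psi$ and $u_Jl_{j_0}$ is the leading term of $p$. So $A$ reduces along $\psi$ to $A_J$. This proves the claim.

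Let $G_J\le L_J$ be the finitely generated subgroup generated by the group elements occurring in $A_J$. Call $J$ \emph{bad} if $G_J$ contains a parabolic. For each bad $J$ choose one such parabolic and exclude its slope. Exclude also the slopes $\mu_i$.

A virtual fiber group of $M$ contains parabolics. So if $J$ is not bad, then $G_J$ is geometrically finite, and Theorem~\ref{filling} gives $G_J\cap R_{K'}=1$ for long $K'$. Fix such a $K'$ and construct a tower with kernel $R_{K'}$ as before. Apply Theorem~\ref{descent} to this tower and each $A_J$ with $J$ not bad. The matrices it produces are invertible over $\Q$. Hence there is a single height function $f'$, a combination of those in the second tower, for which all these $A_J$ are $f'$--invertible. None of the choices so far depends on $\alpha$.

Now let $\alpha$ avoid the excluded slopes. Take $H_\alpha$ and $\phi_\alpha$ from Theorem~\ref{classes}, with a height function $f_\alpha$. The subgroup $H_\alpha$ contains $R_K$, and so it contains every conjugate of $L$. A parabolic killed by $\psi_x(l)=\phi_\alpha(xlx^{-1})$ must have one of the slopes $\alpha_i$. So the set $J$ belonging to $\psi_x$ is never bad. By Lemma~\ref{step}, $A$ is $(nf_\alpha+f')$--invertible for large $n$. Therefore $A_M$ is $f$--invertible for
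$$f=n_0f_0+\dots+n_df_d+nf_\alpha+f'$$
and suitable $n_i$.

This is a height function for a class $\phi$ on the intersection $H$ of $H_\alpha$ with one fixed subgroup from each tower. So $H$ contains $R_K\cap R_{K'}$, and its index is at most a constant times that of $H_\alpha$. On each boundary torus $\phi$ agrees with $n\phi_\alpha$. By Lemma~\ref{fox}, $\phi$ lies in an open fibered cone. The classes that kill multiples of the $\alpha_i$ on all boundary tori form a rational subspace, which contains $\phi$. A nearby rational class in this subspace gives the required fibration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slope}]
Fix one choice of $K$ and $K'$ in Lemma~\ref{mainlemma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For a prime $p$, let $K(\alpha,p)$ consist of the subgroups $\langle\alpha_i\rangle+pP_i$. It is determined by the images of the $\alpha_i$ in the projective line over $\Z/p$, and these images are equidistributed. A given non-trivial element of $P_i$ lies in only one of the $p+1$ possible subgroups when $p$ is large. So we can choose $p$ such that $K=K(\alpha,p)$ is long enough for Lemma~\ref{mainlemma}, except for a proportion at most $\varepsilon/2$ of multislopes.

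There are only finitely many such $K$. So we can choose a second prime $p'$ such that $K'=K(\alpha,p')$ is long enough for all of them, except for a further proportion at most $\varepsilon/2$. The finitely many excluded slopes do not affect the density, and one constant $C$ serves for all pairs $K,K'$.

For each remaining $\alpha$, the normal subgroup $R_K\cap R_{K'}$ contains every $\alpha_i$. So the bundle in Lemma~\ref{mainlemma} extends to a cover of $M(\alpha)$. The boundary curves of its fiber are the meridians of the added solid tori, so the fibration extends too. This proves (1). We note that the cover of $M(\alpha)$ given by $H_0$ has bounded degree and positive first Betti number. This justifies the remark on Haken covers in the introduction.

For (2), let $N\to M$ be a connected cover of degree at most $d$, where $d\ge2$. It has $k\le md$ boundary tori. Suppose that $\alpha$ lifts and that the filled cover $N(\alpha)$ is a bundle. We show that $\alpha$ is a zero of one of $d^{O(d)}$ non-zero polynomials of degree at most $k$, which depend only on $N$. The first polynomial is of the kind studied in \cite{CW2}. For fibered fillings of a single torus, compare \cite{NW}.

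The image of $H^1(N;\C)$ in $H^1(\partial N;\C)$ has dimension $k$. Evaluating on the appropriate $\alpha_i$ on each torus defines a linear map $E_\alpha$ from this image to $\C^k$, which makes sense for all $\alpha\in\C^{2m}$. Suppose each $\alpha_i$ has coordinates $(\sqrt{-1},1)$ in a positively oriented basis, and $\phi$ is in the kernel of $E_\alpha$. Then the values of $\sqrt{-1}\,\phi\cup\bar\phi$ on the tori all have the same sign, and they sum to zero. So $\phi$ vanishes on $\partial N$. Thus $\det E_\alpha$ is a non-zero polynomial of degree $k$.

\medskip\noindent{\bf Case (i)}\quad $\det E_\alpha=0$. Then there is nothing more to prove.

\medskip\noindent{\bf Case (ii)}\quad $\det E_\alpha\ne0$.

\medskip
In this case every class on $N(\alpha)$ vanishes on $\partial N$. So $V=H_1(N(\alpha))/\text{torsion}$ is a quotient of $H_1(N)$ that does not depend on $\alpha$. Lift a fixed triangulation of $M$ to $N$, and add one $2$--cell and one $3$--cell for each solid torus. The tori map trivially to $V$. So, over $\Z V$, the maps $\partial_1$ and $\partial_3$ do not depend on $\alpha$, and $\partial_3$ does not involve the new $2$--cells. Modulo rational combinations of boundaries of cells in $\partial N$, the boundary of each new $2$--cell is linear in $\alpha$.

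Consequently the Reidemeister torsion of $N(\alpha)$ over the field of fractions of $\Z V$ is $\Delta(\alpha)/q$, up to sign and an element of $V$. Here $q$ is a product of minors of $\partial_1$ and $\partial_3$, and $\Delta(\alpha)$ is the complementary minor of $\partial_2$. The coefficient in $\Delta(\alpha)$ of each element of $V$ is a homogeneous polynomial in $\alpha$ of degree $k\ge1$. The matrices have $O(d)$ rows, each containing $O(d)$ monomials. So $\Delta$ and $q$ each involve at most $d^{O(d)}$ elements of $V$.

Since $N(\alpha)$ is a bundle, it is acyclic over the integral Novikov ring of $V$ for an injective homomorphism $V\to\R$ near the fibered class. The torsion is a unit of that ring, so it has leading coefficient $\pm1$. Hence one of the homogeneous polynomials takes, at $\alpha$, the value of a non-zero coefficient of $q$, up to sign. This gives the required list of equations and completes case (ii).

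\medskip
There are $d^{O(d)}$ covers of degree at most $d$. A non-zero polynomial of degree at most $md$ vanishes on a proportion $O(d/T)$ of the multislopes with $|\alpha|\le T$. So the proportion with $\fd(M(\alpha))\le d$ is at most $d^{O(d)}/T$. This tends to zero if $d=c\log T/\log\log T$ and $c$ is small, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tet}]
Take $N=M$ in the definition of $E_\alpha$. Then $\det E_\alpha$ is a non-zero multilinear form. When it does not vanish, it is a fixed multiple of the index of the span of the $\alpha_i$ in the image of $H_1(\partial M)$ in $H_1(M)/\text{torsion}$. So, for a set of $\alpha$ of density one, the torsion subgroup of $H_1(M(\alpha))$ has order at least $|\alpha|^{1/2}$. By Hadamard's inequality this order is at most exponential in the number $t$ of tetrahedra. Hence $\log|\alpha|=O(t)$, and the result follows from Theorem~\ref{main}(1).
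\end{proof}

\end{document}
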